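\documentclass[reqno]{article}
\usepackage{a4,amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\op}{\overline p}

\title{The spectral gap of random hyperbolic surfaces\\ with linearly many cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the spectral gap $\lambda_1$ of a Weil--Petersson random hyperbolic surface of genus $g$ with $n$ cusps tends to zero when $n$ is proportional to $g$, as conjectured by Shen and Wu. More precisely, in the whole range $\sqrt g\ll n=O(g)$ the smallest eigenvalues are of order $\sqrt g/n$, and after rescaling they converge to an explicit Poisson process. We also determine the volumes $V_{g,n}$ up to a subexponential factor, uniformly in $g$ and $n$.
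\end{abstract}

\section{Introduction}

By a surface we mean a connected orientable hyperbolic surface of finite area with labelled cusps. Let $X$ be a surface of genus $g$ with $n$ cusps, chosen according to the normalized Weil--Petersson measure on the moduli space. Its area is $2\pi\chi$, where
\[
\chi=2g-2+n.
\]
Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the min-max values of the Laplacian on $X$. Those below $1/4$ are eigenvalues, and $\lambda_1$ is the \emph{spectral gap}.

The size of the gap depends on the number of cusps. For $n=0$ it tends to $1/4$ in probability (Anantharaman and Monk \cite{AM}), and for $n=O(g^a)$ with $a<1/2$ it stays away from zero (Hide \cite{Hide}). If $n/g\to\infty$ it tends to zero for every surface (Zograf \cite{Z}); for fixed $g$, Hide and Thomas \cite{HT1,HT2} describe the short geodesics and find many small eigenvalues. Shen and Wu \cite{SW} proved that $\lambda_1\to0$ in probability when $\sqrt g\ll n\ll g$. They conjectured that the same holds when $n$ is proportional to $g$; see also the introduction of \cite{BCL}. To our knowledge this case has remained open.

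We prove the conjecture and find the limit law. Let $J_\nu$ be the Bessel functions and $j_0$ the first positive zero of $J_0$, and put
\[
Z(t)=\sum_{d\ge0}\frac{(-2\pi^2)^d\,t^{d+1}}{d!\,(d+1)!},\qquad
r_c=\frac{j_0^2}{8\pi^2}<\frac18,\qquad \mu_c=Z(r_c).
\]
Note that $Z'(t)=J_0(2\pi\sqrt{2t})$. For $0\le\alpha\le1$ the system
\begin{equation}\label{system}
\int_0^1Z'\bigl(rs^2+b(1-s^2)\bigr)ds=0,\qquad
\int_0^1Z\bigl(rs^2+b(1-s^2)\bigr)ds=q,\qquad Z(r)=\alpha q
\end{equation}
has a unique solution with $0\le r\le r_c$ and $r\le b\le1/8$ (Lemma~\ref{LeBessel}). We write $r=r(\alpha)$ and $q=q(\alpha)$.

\begin{theo}\label{ThGap}
Suppose that $g\to\infty$, that $N=n^2/\chi\to\infty$, and that $n/\chi\to\alpha\in[0,1)$. Then for every fixed $j$ the vector $\sqrt N(\lambda_1,\dots,\lambda_j)$ converges in distribution to the first $j$ points of a Poisson process on $(0,\infty)$ with intensity $2K_\alpha x\,dx$. In particular,
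\[
\mathbb P\left\{\lambda_1>x\,\frac{\sqrt{2g-2+n}}{n}\right\}\to e^{-K_\alpha x^2}\qquad(x\ge0).
\]
Here $K_0=\pi^2/4$, and for $\alpha>0$
\[
K_\alpha=\frac{\pi^2z}{2\alpha}\left(\frac{J_1(z)}{J_0(z)}-\frac{J_2(z)}{J_1(z)}\right),\qquad z=2\pi\sqrt{2r(\alpha)}.
\]
\end{theo}

The case $0<\alpha<1$ contains the conjecture, and the case $\alpha=0$ sharpens the theorem of Shen and Wu.

The scale can be guessed as follows. A geodesic of small length $\ell$ that cuts off two cusps produces an eigenvalue close to $\ell/(2\pi^2)$. Let $Y$ count such geodesics of length at most $\varepsilon$, and let $V_{g,n}$ be the volume of the moduli space. Marking one geodesic, and then two, gives
\begin{equation}\label{heur}
\E Y\sim\frac{n^2\varepsilon^2}4\,\frac{V_{g,n-1}}{V_{g,n}},\qquad
\E Y(Y-1)\sim\left(\frac{n^2\varepsilon^2}4\right)^2\frac{V_{g,n-2}}{V_{g,n}}.
\end{equation}
The first moment is of order $N\varepsilon^2$, which suggests a threshold at $\varepsilon=N^{-1/2}$.

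We take our plan from the work of Drmota, Gim\'enez and Noy \cite{DGN} on the maximum degree of series-parallel graphs. They locate an extremal parameter by the first and second moment method. The core of their work is to show, by means of rooted and double rooted generating functions, that the count with two marks factorizes asymptotically. In \eqref{heur} this factorization reads $V_{g,n}V_{g,n-2}\sim V_{g,n-1}^2$. The asymptotic formulas of Mirzakhani and Zograf \cite{MZ} for $n=o(\sqrt g)$, and of Manin and Zograf \cite{MaZ} for fixed $g$, do not reach the linear range. The next theorem provides the factorization in all ranges.

\begin{theo}\label{ThVol}
As $\chi\to\infty$ we have, uniformly in $g$ and $n$,
\begin{equation}\label{ratio}
q_{g,n}:=\frac{(2g-2+n)V_{g,n}}{V_{g,n+1}}=q\left(\frac n{2g+n}\right)+o(1)
\end{equation}
and
\begin{equation}\label{volume}
V_{g,n}=(2g-3+n)!\;e^{F(2g,n)+o(\chi)},
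\end{equation}
where
\[
F(x,y)=x\log(4\pi^2)-\int_0^y\log q\left(\frac t{x+t}\right)dt.
\]
\end{theo}

The function $q$ increases from $q(0)=1/(4\pi^2)\approx0.02533$ to $q(1)=\mu_c\approx0.03162$. These end values are the constants of \cite{M3} and \cite{MaZ}.

Section~\ref{secComb} collects relations between rooted and double rooted volumes, and Section~\ref{secAsymp} solves them in the limit. Section~\ref{secGeo} applies the moment method to short geodesics, and Section~\ref{secEig} passes from geodesics to eigenvalues. Three technical lemmas are proved in Appendices A and B.

Several other ideas are borrowed. Approximate log-convexity as a route to a ratio limit goes back to Kesten \cite{Ke}. The analogue of Theorem~\ref{ThVol} for triangulations is due to Budzinski and Louf \cite{BL}, who also argue by compactness and use a quadratic recursion to exclude splittings into two large parts. Our count of separating curves follows \cite{M3,BCL}, the Poisson approximation follows \cite{MP,HT1}, and the comparison of small eigenvalues with a weighted graph follows Burger \cite{Bur}.

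We close the introduction with the standard facts that we need. The letters $c$ and $C$ denote positive constants that may change from line to line.

\paragraph{Volumes.}
Write
\[
\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g=\int_{\overline{\mathcal M}_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}\,e^{2\pi^2\kappa_1}\ \ge0.
\]
By \cite{M2}, the moduli space of surfaces with geodesic boundaries of lengths $L_1,\dots,L_n$ has orbifold volume
\[
V_{g,n}(L_1,\dots,L_n)=\sum_{d_1,\dots,d_n}\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g\prod_i\frac{L_i^{2d_i}}{2^{d_i}d_i!}.
\]
Length zero stands for a cusp. Quantities with $2g-2+n\le0$ or with a negative index are zero. By \cite[Lemma 3.2]{M3} we have, for all $g,n$ with $\chi>0$,
\begin{gather}
V_{g,n}\le V_{g,n}(L_1,\dots,L_n)\le e^{(L_1+\dots+L_n)/2}\,V_{g,n},\label{bdL}\\
(2d+1)!!\,\langle\tau_d\tau_0^{n-1}\rangle_g\le4^{-d}\,V_{g,n},\label{bdpsi}\\
c\le q_{g,n}\le C.\label{bdq}
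\end{gather}
Put $W_{g,n}=V_{g,n}/(\chi-1)!$. Then
\begin{equation}\label{W}
W_{g,n+1}=W_{g,n}/q_{g,n},\qquad W_{g,3}=(4\pi^2)^{2g}e^{o(g)}\quad(g\to\infty).
\end{equation}
The first relation is the definition of $q_{g,n}$, and the second is a weak form of the asymptotic formula of \cite{MZ}.

\paragraph{Geodesics.}
All geodesics are simple and closed, and $\ell(\cdot)$ and $|\cdot|$ denote length and area. A \emph{punctured disc of size $m$} is a subsurface of genus zero with one boundary geodesic and $m+1$ cusps. Its area is $2\pi m$.

Fix a topological type of a $k$-tuple of disjoint geodesics, including the position of the labelled cusps. Mirzakhani's integration formula \cite{M1} states that the expected number of tuples of this type with lengths in a set $B$ is
\begin{equation}\label{MIF}
\frac1{V_{g,n}}\int_BV_{\rm cut}(\ell_1,\dots,\ell_k)\,\ell_1\cdots\ell_k\,d\ell_1\cdots d\ell_k,
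\end{equation}
up to a symmetry factor. Here $V_{\rm cut}$ is the product of the volume polynomials of the parts obtained by cutting along the geodesics. The symmetry factor is at most $1$, and it equals $1$ if all the geodesics bound punctured discs. The formula also holds for random surfaces with a boundary of fixed length.

By the collar lemma \cite{Bus}, a geodesic of length $\ell$ has an embedded collar with metric
\[
d\rho^2+\ell^2\cosh^2\!\rho\;d\theta^2,\qquad \sinh|\rho|<1/\sinh(\ell/2),\quad\theta\in\mathbb R/\mathbb Z.
\]
Distinct geodesics of length at most $1$ have disjoint collars, and each half of such a collar has width and area greater than $1$.

\section{Volumes: combinatorics}\label{secComb}

In this section we treat volumes as counting sequences. Cusps play the role of labelled vertices, and additional boundary components play the role of roots.

\subsection{Rooted surfaces}

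For a root of length $L$ and $n$ further cusps we put
\[
v_{g,n}(L)=\frac{V_{g,n+1}(L,0,\dots,0)}{n!}=\sum_{d\ge0}p_d(g,n)\frac{L^{2d}}{(2d+1)!},\qquad
p_d(g,n)=\frac{(2d+1)!!}{n!}\langle\tau_d\tau_0^n\rangle_g,
\]
and $v_{g,n}=v_{g,n}(0)$. By \eqref{bdpsi} and the definition of $q_{g,n}$,
\begin{equation}\label{mu}
0\le p_d(g,n)\le4^{-d}v_{g,n},\qquad
\mu_{g,n}:=\frac{v_{g,n-1}}{v_{g,n}}=\frac n\chi\,q_{g,n}.
\end{equation}
The first identity below is Mirzakhani's recursion in its Virasoro form, and the second is the dilaton equation.

\begin{lemma}[From \cite{LX,MS} and \cite{DN}]
Let $\beta_j=(-2\pi^2)^j/(j!\,(2j+1)!!)$. For $\chi\ge1$ and $d\ge0$,
\begin{align}
\sum_{j\ge0}\beta_j\,p_{d+j}(g,n)={}&p_{d-1}(g,n-1)
+\frac12\sum_{i+j=d-2}\ \sum_{\substack{g_1+g_2=g\\ n_1+n_2=n}}p_i(g_1,n_1)\,p_j(g_2,n_2)\notag\\
&+\frac1{2\,n!}\sum_{i+j=d-2}(2i+1)!!\,(2j+1)!!\,\langle\tau_i\tau_j\tau_0^n\rangle_{g-1},\label{vir}\\
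\chi V_{g,n}={}&\sum_{j\ge0}\frac{(-2\pi^2)^j}{j!}\,\langle\tau_{j+1}\tau_0^n\rangle_g.\label{dil}
\end{align}
\end{lemma}

In genus zero the generating functions are explicit.

\begin{lemma}[From \cite{KMZ,MaZ,Wi}]
The series $R(x)=\sum_{n\ge1}V_{0,n+2}\,x^n/n!$ satisfies $Z(R(x))=x$, and
\[
\sum_{n}\langle\tau_i\tau_0^{n+1}\rangle_0\,\frac{x^n}{n!}=\frac{R(x)^{i+1}}{(i+1)!}.
\]
\end{lemma}

Since $r_c$ is the first positive zero of $Z'$, Pringsheim's theorem shows that $R$ has radius of convergence $\mu_c$, and $R(\mu_c)=r_c$. Integration gives, for $0\le\mu\le\mu_c$,
\begin{equation}\label{h}
h_i(\mu):=\sum_np_i(0,n)\mu^n=\frac{(2i+1)!!}{(i+1)!}\int_0^{R(\mu)}t^{i+1}Z'(t)\,dt.
\end{equation}

\subsection{Double rooted surfaces}

The double rooted volumes $u_{g,n}=V_{g,n+2}/n!$ control the quadratic term of \eqref{vir}.

\begin{lemma}\label{LeDouble}
Let $\chi\ge3$. In the sums below $g_1+g_2=g$, $n_1+n_2=n$ and $s_i=2g_i+n_i-1$. For every $s\ge1$ we have
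\begin{gather}
6\sum u_{g_1,n_1}u_{g_2,n_2}\le u_{g,n},\label{conv}\\
V_{g-1,n}\le C\chi^{-2}\,V_{g,n},\label{genus}\\
\sum_{s_1,s_2\ge s}v_{g_1,n_1}v_{g_2,n_2}\le\frac Cs\,v_{g,n}.\label{tail}
\end{gather}
\end{lemma}

\begin{proof}
The KdV relation for volumes (\cite{LX}; recursion Ia in \cite{M3,MZ}) is
\[
12\,\langle\tau_1\tau_0^{n+1}\rangle_g=V_{g-1,n+4}+6\,n!\sum u_{g_1,n_1}u_{g_2,n_2}.
\]
By \eqref{bdpsi} the left side is at most $V_{g,n+2}$. This gives \eqref{conv}. It also gives $V_{g-1,n+4}\le V_{g,n+2}$, and \eqref{genus} follows by \eqref{bdq}.

Next, \eqref{bdq} implies $v_{g_i,n_i}\le Cu_{g_i,n_i}/s_i$ and $u_{g,n}\le C\chi v_{g,n}$. Since $s_1+s_2=\chi$, every term of \eqref{tail} has $s_1s_2\ge s\chi/2$. Hence \eqref{tail} follows from \eqref{conv}.
\end{proof}

One half of the desired factorization holds simply because a variance is non-negative.

\begin{lemma}\label{LeConvex}
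If $\chi\to\infty$ and $n/\chi\to\alpha>0$, then for every fixed $L\ge0$
\[
v_{g,n-1}(L)^2\le(1+o(1))\,v_{g,n}(L)\,v_{g,n-2}(L).
\]
\end{lemma}

\begin{proof}
Take a random surface with $n$ cusps and one boundary of length $L$. Let $Y$ count its punctured discs of size $1$ with boundary length at most $\varepsilon=n^{-1/4}$. These discs are disjoint. The volume polynomials have non-negative coefficients and satisfy \eqref{bdL}, so replacing one or two lengths in $[0,\varepsilon]$ by zero changes a volume by a factor $1+O(\varepsilon^2)$. The enclosed cusps can be chosen in $\binom n2$ ways for one disc, and in $\binom n2\binom{n-2}2$ ways for two. Thus \eqref{MIF} gives
\[
\E Y\sim\frac{n\varepsilon^2}4\,\frac{v_{g,n-1}(L)}{v_{g,n}(L)},\qquad
\E Y(Y-1)\sim\left(\frac{n\varepsilon^2}4\right)^2\frac{v_{g,n-2}(L)}{v_{g,n}(L)}.
\]
By \eqref{bdL}, \eqref{bdq} and \eqref{mu} we have $\E Y\to\infty$. The claim follows from $\E Y(Y-1)\ge(\E Y)^2-\E Y$.
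\end{proof}

\section{Volumes: asymptotics}\label{secAsymp}

Here $(g,n)$ runs through a sequence with $\chi\to\infty$ and $n/\chi\to\alpha\in[0,1]$. We first assume that neighbouring ratios $\mu_{g,n}$ have a common limit, and we identify this limit. Then we remove the assumption.

\subsection{Regular sequences}

If $\alpha>0$, we call the sequence \emph{regular with parameter $\mu$} if $\mu_{g,n-k}\to\mu$ for every fixed $k\in\mathbb Z$. Note that $\mu>0$ in this case. Every sequence with $\alpha=0$ is called regular with parameter $0$.

\begin{prop}\label{ProReg}
Along a regular sequence we have $q_{g,n}\to q(\alpha)$ and $\mu=\alpha q(\alpha)$.
\end{prop}

The proof uses two analytic lemmas, which are proved in Appendix~A. Put
\[
M(r,w)=\int_0^1Z'\bigl(rs^2+w(1-s^2)\bigr)\,ds.
\]

\begin{lemma}\label{LeBessel}
For $0\le r\le r_c$ the function $M(r,\cdot)$ has exactly one zero $b(r)$ in the complex disc $|w|\le1/8$. This zero is simple and lies in $[r,1/8]$. The function
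\[
Q(r)=\int_0^1Z\bigl(rs^2+b(r)(1-s^2)\bigr)\,ds
\]
is continuous and non-decreasing, with $Q(0)=1/(4\pi^2)$ and $Q(r_c)=\mu_c$. Moreover, $Z/Q$ is an increasing bijection from $[0,r_c]$ onto $[0,1]$.
\end{lemma}

In particular \eqref{system} has a unique solution, and $q(\alpha)=Q(r(\alpha))$ is continuous and non-decreasing.

\begin{lemma}\label{LeWH}
Let $0\le\mu\le\mu_c$ and $r=R(\mu)$. Suppose that $\op_{-1}=0$, $\op_0=1$, $|\op_d|\le4^{-d}$, and
\begin{equation}\label{lin}
\sum_{j\ge0}\beta_j\,\op_{d+j}=\mu\,\op_{d-1}+\sum_{i+j=d-2}h_i(\mu)\,\op_j\qquad(d\ge0).
\end{equation}
Then
\[
\op_d=\frac{(2d+1)!!}{d!}\int_0^1\bigl(rs^2+b(r)(1-s^2)\bigr)^d\,ds.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{ProReg}]
We first check that $\mu\le\mu_c$. We may assume $\mu>0$. Since $u_{g,n-1}=nv_{g,n}$, we have $u_{g,n-k}/u_{g,n}\to\mu^k$. The terms of \eqref{conv} with $g_1=0$ then show that the series $R(\mu)$ converges.

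It suffices to prove the claim along a subsequence of any given subsequence. So by \eqref{mu} we may assume that the limits
\[
\op_d=\lim p_d(g,n)/v_{g,n}\in[0,4^{-d}]
\]
exist. We claim that
\begin{equation}\label{shift}
p_d(g,n-k)/v_{g,n}\to\mu^k\,\op_d\qquad(d\ge0,\ k\ge1).
\end{equation}
For $\alpha=0$ this follows from \eqref{bdq} and \eqref{mu}. For $\alpha>0$, pass to a further subsequence along which the left side converges for all $d\ge0$ and $k\in\mathbb Z$. By dominated convergence the limits
\[
\phi_k(L)=\mu^{-k}\lim v_{g,n-k}(L)/v_{g,n}
\]
exist and can be computed coefficientwise. By \eqref{bdL} they lie in $[1,e^{L/2}]$, and by Lemma~\ref{LeConvex} the sequence $\log\phi_k(L)$ is convex in $k$. A bounded convex sequence on $\mathbb Z$ is constant. Hence $\phi_k=\phi_0$, and comparing coefficients gives \eqref{shift}.

Now fix $d$, divide \eqref{vir} by $v_{g,n}$, and pass to the limit. The left side converges by dominated convergence. By \eqref{bdL}, the last term of \eqref{vir} contributes $O(V_{g-1,n+2}/V_{g,n+1})$, which is $O(1/\chi)$ by \eqref{bdq} and \eqref{genus}. In the quadratic term we fix a large $s$ and distinguish three kinds of summands.
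\begin{itemize}
\item Those with $s_1,s_2\ge s$ contribute $O(1/s)$ in total, by \eqref{tail}.
\item Those with $s_1<s$ and $g_1\ge1$, or with $s_2<s$ and $g_2\ge1$, are bounded in number. Each of them tends to zero, by \eqref{bdq} and \eqref{genus}.
\item Those with $s_1<s$ and $g_1=0$, or with $s_2<s$ and $g_2=0$, converge by \eqref{shift}. Together they give $\sum_{i+j=d-2}\op_j\sum_{k\le s}p_i(0,k)\mu^k$.
\end{itemize}
Letting $s\to\infty$ we obtain \eqref{lin}.

Thus Lemma~\ref{LeWH} applies, with $r=R(\mu)$. By \eqref{dil} and dominated convergence,
\[
q_{g,n}\to\sum_{j\ge0}\frac{(-2\pi^2)^j}{j!}\,\frac{\op_{j+1}}{(2j+3)!!}=Q(r).
\]
Finally \eqref{mu} gives $Z(r)=\mu=\alpha Q(r)$, so that $r=r(\alpha)$ by Lemma~\ref{LeBessel}.
\end{proof}

\subsection{General sequences}

\begin{proof}[Proof of Theorem~\ref{ThVol}]
By compactness and the continuity of $q$, it is enough for \eqref{ratio} to show that every sequence with $n/\chi\to\alpha$ has a subsequence along which $q_{g,n}\to q(\alpha)$. For $\alpha=0$ this is Proposition~\ref{ProReg}.

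Let $\alpha>0$, and pass to a subsequence along which $\mu_k=\lim\mu_{g,n-k}$ exists for every $k\in\mathbb Z$. The sequence $(\mu_k)$ is bounded, and it is non-decreasing by Lemma~\ref{LeConvex}. Let $\mu_+$ and $\mu_-$ be its limits at $+\infty$ and $-\infty$. Choose integers $l\to\infty$ so slowly that $l=o(\chi)$ and
\[
\max_{|k|\le2l}|\mu_{g,n-k}-\mu_k|\to0.
\]
The sequences $(g,n-l)$ and $(g,n+l)$ are then regular with parameters $\mu_+$ and $\mu_-$, and they have the same $\alpha$. Proposition~\ref{ProReg} gives $\mu_+=\mu_-=\alpha q(\alpha)$. Hence $\mu_0=\alpha q(\alpha)$, which by \eqref{mu} proves \eqref{ratio}.

Formula \eqref{volume} follows from \eqref{W}, \eqref{bdq} and \eqref{ratio} by summing $\log q_{g,i}$ over $i$. The sum can be replaced by an integral because $\log q(t/(2g+t))$ is bounded and monotone in $t$.
\end{proof}

\section{Short geodesics}\label{secGeo}

From now on we work under the assumptions of Theorem~\ref{ThGap}. Constants may depend on $\alpha$, and $g$ is taken large enough. Put
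\[
\delta=N^{-1/5},\qquad\delta_1=N^{-9/20}.
\]
Let $\mathcal S$ be the set of geodesics $\gamma$ of length at most $\delta$ that bound a punctured disc. We denote this disc by $D_\gamma$ and its size by $m(\gamma)$. Since $g\ge1$, the disc is unique, and two such discs are either disjoint or nested.

\subsection{Separating curves}

A \emph{cut} is a family of disjoint geodesics that divides a surface into two connected sides, each geodesic being adjacent to both. It has \emph{size} $m$ if the smaller side has area $2\pi m$.

\begin{prop}\label{ProCut}
The following statements hold with probability tending to one.
\begin{enumerate}
\item[(i)] If a cut of $X$ of size $m$ has total length at most $\delta m$, then its smaller side is a punctured disc and $m\le\log^2N$. In particular $m(\gamma)\le\log^2N$ for all $\gamma\in\mathcal S$.
\item[(ii)] If $\gamma\in\mathcal S$ and $\ell(\gamma)\le\delta_1$, then $D_\gamma$ is disjoint from $D_{\gamma'}$ for every other $\gamma'\in\mathcal S$.
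\end{enumerate}
\end{prop}

The volume estimate behind this is the following.

\begin{lemma}\label{LeSplit}
Let $k\ge1$, $g_1+g_2+k-1=g$, $n_1+n_2=n$, and $1\le m=2g_1-2+n_1+k\le\chi/2$. Then
\[
\Omega:=\binom n{n_1}\frac{V_{g_1,n_1+k}\,V_{g_2,n_2+k}}{V_{g,n}}\le
\begin{cases}CNe^{-cm}&\text{if }(g_1,k)=(0,1),\\ C^ke^{-cm}&\text{otherwise.}\end{cases}
\]
\end{lemma}

\begin{proof}
Since $\alpha<1$, we can fix $0<q_-<\mu_c<q_+$ and $\vartheta$ with $\alpha q_+/q_-<\vartheta<1$. Put $a=m-n_1=2g_1+k-2$. Then $a=-1$ if $(g_1,k)=(0,1)$, and $a\ge0$ otherwise. Also $g_1+k\le a+2$. Let $\varepsilon>0$ be small.

\emph{Case 1: $m\le\varepsilon\chi$.} By \eqref{ratio} we have $q_{g_1,i}\ge q_-$ as soon as $i\ge C(g_1+1)$. Together with \eqref{bdq} and \eqref{W} this gives
\[
V_{g_1,n_1+k}\le m!\,C^{a+2}\,q_-^{-n_1}.
\]
We pass from $(g,n)$ to $(g_2,n_2+k)$ in three stages. First we remove $n_1$ cusps. By \eqref{ratio} and $q\le\mu_c$, each removal multiplies the volume by at most $q_+/\chi$ if $\varepsilon$ is small. Then we add $k$ cusps, using \eqref{bdq}. Finally we lower the genus $g_1+k-1$ times, using \eqref{genus}. Therefore
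\[
V_{g_2,n_2+k}/V_{g,n}\le C^{a+2}\chi^{-a}(q_+/\chi)^{n_1}.
\]
Since $m!/n_1!\le m^a$, we conclude that
\[
\Omega\le C^{a+2}\left(\frac m\chi\right)^a\left(\frac{nq_+}{\chi q_-}\right)^{n_1},
\]
where $C$ does not depend on $\varepsilon$. Fix $\varepsilon$ so small that also $C\varepsilon\le\vartheta$. If $a\ge0$, then $\Omega\le C^2\vartheta^m$. If $a=-1$, then $n_1=m+1$ and $\Omega=O(\chi(n/\chi)^2\vartheta^{m-1})=O(N\vartheta^m)$.

\emph{Case 2: $m>\varepsilon\chi$.} The function $F$ is continuous, non-negative and homogeneous of degree one on the closed quadrant. Since $q$ is non-decreasing, $F(1,\cdot)$ is concave. Hence $F$ is concave, and so superadditive. It is also Lipschitz in its second variable. Therefore
\[
F(2g_1,n_1+k)+F(2g_2,n_2+k)\le F(2g,n)+Ck,
\]
and \eqref{volume} gives
\[
\Omega\le C^ke^{o(\chi)}\binom n{n_1}\Big/\binom\chi m.
\]
Consider $\binom{x+y}x$ as $(x,y)$ decreases in unit steps from $(m+1,\chi-m+1)$ to $(n_1,n_2)$. Its initial value is $O(\binom\chi m)$, and no step increases it. There are $2g$ steps, so one coordinate decreases at least $g$ times. If we do these steps first, each multiplies the value by at most $1-\varepsilon/2$. Since $g\ge c\chi$, we obtain $\Omega\le C^ke^{-c\chi}$.
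\end{proof}

\begin{proof}[Proof of Proposition~\ref{ProCut}]
(i) By \eqref{MIF} and \eqref{bdL}, the expected number of cuts with parameters $(g_1,n_1,k)$ and total length at most $\delta m$ is bounded by
\[
\Omega\,e^{\delta m}\,(\delta m)^{2k}/(2k)!.
\]
For given $m$ and $k$ there are at most $m+2$ pairs $(g_1,n_1)$. Summing over $k\ge1$ and $m$, we find that the cuts whose smaller side is not a punctured disc contribute
\[
O\Bigl(\delta^2\sum_mm^3e^{-cm+C\delta m}\Bigr)=o(1).
\]
The punctured discs with $m>\log^2N$ contribute $O\bigl(N\sum_{m>\log^2N}m^2e^{-cm+\delta m}\bigr)=o(1)$.

(ii) Consider nested discs of sizes $m'<m\le\log^2N$. By \eqref{conv}, which for $g=0$ and $n\le4$ follows in the same way from the KdV relation,
\[
\sum_{m'}\binom{m+1}{m'+1}V_{0,m'+2}\,V_{0,m-m'+2}\le(m+1)V_{0,m+2}.
\]
Hence, by \eqref{MIF} and Lemma~\ref{LeSplit}, the expected number of such pairs with one boundary of length at most $\delta_1$ and the other of length at most $\delta$ is $O(N\delta^2\delta_1^2)=O(N^{-3/10})$.
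\end{proof}

\subsection{Punctured discs}

For $\gamma\in\mathcal S$ put
\[
\xi(\gamma)=\frac{\ell(\gamma)}{\pi|D_\gamma|}=\frac{\ell(\gamma)}{2\pi^2m(\gamma)}.
\]

\begin{prop}\label{ProPoisson}
The point process $\{\sqrt N\,\xi(\gamma):\gamma\in\mathcal S\}$ converges in distribution on $[0,\infty)$ to a Poisson process with intensity $2K_\alpha x\,dx$.
\end{prop}

\begin{proof}
Write $q=q(\alpha)$ and
\[
c_m=\frac{V_{0,m+2}}{(m+1)!}\,q^m\alpha^{m-1}\qquad(m\ge1),
\]
with $0^0=1$. Fix sizes $m_1,\dots,m_k$ with sum $s$, and bounded intervals $I_1,\dots,I_k\subset[0,\infty)$. We count the tuples of distinct $\gamma_1,\dots,\gamma_k\in\mathcal S$ with $m(\gamma_i)=m_i$ and $\sqrt N\ell(\gamma_i)\in I_i$. By \eqref{MIF} and \eqref{bdL}, the expected number of such tuples with disjoint discs is
\[
(1+o(1))\,\frac{n!}{(n-s-k)!}\,\frac{V_{g,n-s}}{V_{g,n}}\,\prod_{i=1}^k\frac{V_{0,m_i+2}}{(m_i+1)!\,N}\int_{I_i}t\,dt.
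\]
By Theorem~\ref{ThVol} we have $V_{g,n-s}/V_{g,n}\sim(q/\chi)^s$. Hence this expression tends to the product
\[
\prod_{i=1}^kc_{m_i}\int_{I_i}t\,dt.
\]
Suppose instead that only $k'<k$ of the discs are outermost, with total size $s'$. Such tuples contribute $O(n^{s'+k'}\chi^{-s'}N^{-k})=O(N^{k'-k})=o(1)$.

By the method of factorial moments, the rescaled boundary lengths for finitely many sizes $m$ therefore converge jointly to independent Poisson processes with intensities $c_mt\,dt$. By Lemma~\ref{LeSplit}, the expected number of $\gamma\in\mathcal S$ with $m_0<m(\gamma)\le\log^2N$ and $\sqrt N\xi(\gamma)\le x$ is $O(x^2\sum_{m>m_0}m^2e^{-cm})$, which is small for large $m_0$. Still larger sizes are excluded by Proposition~\ref{ProCut}. Thus the points $\sqrt N\xi(\gamma)$ converge to a Poisson process whose mean on $[0,x]$ is
\[
2\pi^4x^2\sum_{m\ge1}m^2c_m.
\]

It remains to evaluate the sum. For $\alpha=0$ it equals $c_1=1/(8\pi^2)$, which gives $K_0=\pi^2/4$. For $\alpha>0$ put $r=r(\alpha)$ and $\mu=\alpha q=Z(r)<\mu_c$. From $m^2/(m+1)=m-1+1/(m+1)$ we get
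\[
\alpha\sum_mm^2c_m=\mu R'(\mu)-R(\mu)+\frac1\mu\int_0^\mu R(x)\,dx=\frac{Z(r)}{Z'(r)}-\frac1{Z(r)}\int_0^rZ(t)\,dt.
\]
With $z=2\pi\sqrt{2r}$ we have $Z'(r)=J_0(z)$, $Z(r)=zJ_1(z)/(4\pi^2)$ and $\int_0^rZ=z^2J_2(z)/(16\pi^4)$. This gives the stated value of $K_\alpha$.
\end{proof}

\section{Small eigenvalues}\label{secEig}

List $\mathcal S$ as $\gamma_1,\gamma_2,\dots$ in such a way that the numbers $\xi_i=\xi(\gamma_i)$ are non-decreasing. We show that they account for the bottom of the spectrum.

\begin{prop}\label{ProEig}
For every fixed $j\ge1$ we have $\lambda_j/\xi_j\to1$ in probability.
\end{prop}

We need a version, for surfaces with boundary, of the bound on the Cheeger constant in terms of geodesics that is used in \cite{M3}. It is proved in Appendix~B.

\begin{lemma}\label{LePoinc}
Let $Y$ be one of the parts obtained by cutting $X$ along separating geodesics of length at most $1$. Suppose that every cut of $Y$ by interior geodesics has length at least $H$ times the area of its smaller side. Then every $f\in H^1(X)$, with mean $f_Y$ on $Y$, satisfies
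\[
\int_Y(f-f_Y)^2\le16\left(1+\frac1H\right)^2\int_Y|\nabla f|^2.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{ProEig}]
By Propositions~\ref{ProCut} and \ref{ProPoisson} we may assume that (i) and (ii) hold, that $\mathcal S$ has at least $j$ elements, and that $\xi_j\le N^{-1/2}\log N$. Then $\gamma_1,\dots,\gamma_j$ have length at most $\delta_1$, so their discs are disjoint. All norms below are in $L^2(X)$.

\emph{Upper bound.} Define $\omega$ by $\sinh\omega=\delta^{-1/2}$. For $i\le j$, the band $|\rho|\le\omega$ lies in the collar of $\gamma_i$ and has area $o(1)$. Let $f_i$ equal the indicator of $D_{\gamma_i}$ outside this band, and interpolate inside it by a function of $\rho$ with derivative proportional to $1/\cosh\rho$. Then
\[
\|\nabla f_i\|^2=\ell(\gamma_i)\Big/\int_{-\omega}^{\omega}\frac{d\rho}{\cosh\rho}\sim\frac{\ell(\gamma_i)}\pi,\qquad\|f_i\|^2\sim|D_{\gamma_i}|.
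\]
The supports of the $f_i$ are disjoint and have total area $o(|X|)$. By the Cauchy--Schwarz inequality, adding a constant to a linear combination of the $f_i$ leaves its norm at least $1-o(1)$ times as large. The min-max principle on the span of $1,f_1,\dots,f_j$ now gives $\lambda_j\le(1+o(1))\xi_j$.

\emph{Lower bound.} Cut $X$ along all of $\mathcal S$, and let $Y$ be one of the parts. Every boundary curve of $Y$ separates $X$. Hence a cut of $Y$ is also a cut of $X$, and its sides in $X$ are at least as large as in $Y$. Let $m$ be its size in $X$. By (i), either its length exceeds $\delta m$, or it bounds a punctured disc and $m\le\log^2N$. In the latter case its length exceeds $\delta$, because it does not belong to $\mathcal S$. Thus Lemma~\ref{LePoinc} applies with $H=\delta/(2\pi\log^2N)$.

For $f\in H^1(X)$ let $\bar f$ be the function that equals $f_Y$ on each part $Y$. We have shown that
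\begin{equation}\label{poinc}
\|f-\bar f\|^2\le\Pi\,\|\nabla f\|^2,\qquad\Pi=O(N^{2/5}\log^4N).
\end{equation}
Write
\[
\bar f=a_0+\sum_{\gamma\in\mathcal S}a_\gamma\mathbf 1_{D_\gamma},
\]
so that $a_\gamma$ is the jump of $\bar f$ across $\gamma$.

We now bound the jumps. Let $T_\gamma$ be the collar of $\gamma$, and let $\Phi(\rho)$ be the mean of $f$ on the circle at height $\rho$. For any two heights $\rho_-$ and $\rho_+$, the Cauchy--Schwarz inequality gives
\[
|\Phi(\rho_+)-\Phi(\rho_-)|^2\le\int\frac{d\rho}{\cosh\rho}\int\Phi'(\rho)^2\cosh\rho\,d\rho\le\frac\pi{\ell(\gamma)}\int_{T_\gamma}|\nabla f|^2.
\]
On each half $T_\gamma^\pm$ of the collar $\bar f$ is constant, and the area exceeds $1$. So we can choose $\rho_\pm$ in that half with $|\Phi(\rho_\pm)-\bar f|^2\le\int_{T_\gamma^\pm}(f-\bar f)^2$. Put $\ell_1(\gamma)=\min\{\ell(\gamma),\delta_1\}$. Since the collars are disjoint, Minkowski's inequality and \eqref{poinc} yield
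\begin{equation}\label{jump}
\Bigl(\sum_{\gamma\in\mathcal S}\frac{\ell_1(\gamma)}\pi\,a_\gamma^2\Bigr)^{1/2}\le\bigl(1+\sqrt{\delta_1\Pi}\,\bigr)\|\nabla f\|=(1+o(1))\|\nabla f\|.
\end{equation}

Now impose the $j$ linear conditions $a_0=a_{\gamma_1}=\dots=a_{\gamma_{j-1}}=0$. Nested discs have different sizes, so no point lies in more than $\log^2N$ discs. Together with (ii) this gives
\[
\|\bar f\|^2\le\sum_{\ell(\gamma)\le\delta_1}|D_\gamma|\,a_\gamma^2+2\pi\log^4N\sum_{\ell(\gamma)>\delta_1}a_\gamma^2\le\frac1{\xi_j}\sum_{\gamma\in\mathcal S}\frac{\ell_1(\gamma)}\pi\,a_\gamma^2.
\]
In the last step we used that $\xi(\gamma)\ge\xi_j$ whenever $a_\gamma\ne0$, and that $\xi_j\log^4N=o(\delta_1)$. Since $\Pi\xi_j\to0$, it follows from \eqref{poinc} and \eqref{jump} that
\[
\|f\|\le\|\bar f\|+\|f-\bar f\|\le(1+o(1))\,\xi_j^{-1/2}\|\nabla f\|
\]
on a subspace of codimension at most $j$. Hence $\lambda_j\ge(1-o(1))\xi_j$.
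\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThGap}]
Combine Propositions~\ref{ProPoisson} and \ref{ProEig}.
\end{proof}

\begin{rem}
By passing to subsequences, Theorem~\ref{ThGap} and Zograf's bound \cite{Z} show that $\lambda_1\to0$ in probability whenever $g\to\infty$ and $n/\sqrt g\to\infty$. We do not obtain a limit law for $\alpha=1$. Since $K_\alpha\to\infty$ as $\alpha\to1$, a different scale is to be expected there.
\end{rem}

\section*{Appendix A}

\begin{proof}[Proof of Lemma~\ref{LeBessel}]
Let $y_1<y_2<\cdots$ be the positive zeros of $J_1$. It is classical that $y_1>3.8$ and $\sum_ky_k^{-2}=1/8$. The product formula for $J_1$ gives
\[
Z''(t)=-2\pi^2\prod_{k\ge1}\left(1-\frac{8\pi^2t}{y_k^2}\right).
\]
We have $\pi^2/y_k^2<1/\sqrt2$, and $\arcsin x\le\pi x/(2\sqrt2)$ on $[0,1/\sqrt2]$. For $|t|\le1/8$ the argument of the product is therefore bounded in modulus by
\[
\sum_k\arcsin\frac{\pi^2}{y_k^2}\le\frac\pi2\cdot\frac{\pi^2}{8\sqrt2}<\frac\pi2.
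\]
Hence $\operatorname{Re}Z''<0$ on this disc, and so $\operatorname{Re}\partial_wM(r,w)<0$ for $|w|\le1/8$. Integrating along segments shows that $M(r,\cdot)$ is injective there. Moreover $M(r,r)=Z'(r)\ge0$, while
\[
M(r,1/8)\le M(0,1/8)=\sum_{j\ge0}\frac{(-\pi^2)^j}{(2j+1)!}=\frac{\sin\pi}\pi=0.
\]
Here we used $\int_0^1(1-s^2)^jds=2^jj!/(2j+1)!!$. This proves the claims on $b=b(r)$. It also shows that $b$ is smooth, with $b(0)=1/8$ and $b(r_c)=r_c$. Thus $Q(r_c)=\mu_c$, and termwise integration gives $Q(0)=(\sin\pi-\pi\cos\pi)/(4\pi^3)=1/(4\pi^2)$.

Put $\sigma=1-s^2$, $T=rs^2+b\sigma$ and $f=-Z''(T)>0$. All integrals below are over $0\le s\le1$. Differentiating $\int Z'(T)=0$ with respect to $r$ gives $1-b'=\int f/\int\sigma f$. The same relation $\int Z'(T)=0$ gives
\[
Q'(r)=\int(s^2+b'\sigma)Z'(T)=(1-b')\int\bigl(s^2-\tfrac13\bigr)Z'(T).
\]
Since $\partial_sZ'(T)=2(b-r)sf$, integration by parts yields
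\[
0=\int Z'(T)=Z'(r)-2(b-r)\int s^2f,\qquad
\int\bigl(s^2-\tfrac13\bigr)Z'(T)=\frac23(b-r)\int s^2\sigma f.
\]
Consequently
\[
Q'(r)=\frac{Z'(r)}3\cdot\frac{\int f\,\int s^2\sigma f}{\int s^2f\,\int\sigma f}.
\]
As $s^2$ increases and $\sigma$ decreases, Chebyshev's integral inequality shows that the last fraction is at most $1$. Hence $0\le Q'\le Z'/3$. It follows that $Q-Z$ decreases to zero on $[0,r_c]$, so $Q\ge Z$. Therefore $(Z/Q)'\ge2Z'/(3Q)>0$ on $[0,r_c)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LeWH}]
We use a Wiener--Hopf factorization. The Laurent series
\[
P(w)=\sum_{d\ge0}\frac{\op_d}{(2w)^{d+1}},\qquad
G(w)=\sum_{j\ge0}\beta_j(2w)^j-\frac\mu{2w}-\sum_{i\ge0}\frac{h_i(\mu)}{(2w)^{i+2}}
\]
converge for $|w|>1/8$ and $|w|>r$, respectively. Equation \eqref{lin} says that $GP$ contains no negative powers of $w$. So $GP$ extends to an entire function.

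Let $w>r$ be real. Termwise integration shows that the first sum in $G$ equals
\[
\frac1{2w}\int_0^w\frac{Z'(t)\,dt}{\sqrt{1-t/w}}.
\]
By \eqref{h}, $\mu=\int_0^rZ'$ and the binomial series, the terms subtracted from it add up to the same integral taken over $[0,r]$. Substituting $t=rs^2+w(1-s^2)$ in the remaining integral over $[r,w]$, we get
\[
G(w)=\sqrt{1-r/w}\;M(r,w).
\]
By analytic continuation this holds for all $|w|>r$.

The function $S(w)=2\sqrt{1-r/w}\,P(w)$ is analytic for $|w|>1/8$, and $S(w)\sim1/w$ at infinity. Since $S=2GP/M(r,\cdot)$, it is meromorphic in the plane. By Lemma~\ref{LeBessel} its only possible pole is a simple one at $b=b(r)$. Liouville's theorem gives $S(w)=1/(w-b)$, that is,
\[
\sum_{d\ge0}\frac{\op_d}{(2w)^d}=\frac1{(1-b/w)\sqrt{1-r/w}}.
\]
Equivalently, $\op_d=2b\,\op_{d-1}+(2d-1)!!\,r^d/d!$. On the other hand, integration by parts shows that $I_d=\int_0^1(rs^2+b(1-s^2))^dds$ satisfies $(2d+1)I_d=r^d+2db\,I_{d-1}$. Hence $(2d+1)!!\,I_d/d!$ obeys the same recursion as $\op_d$, with the same initial value.
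\end{proof}

\section*{Appendix B}

\begin{proof}[Proof of Lemma~\ref{LePoinc}]
We first extend the hypothesis to sides that need not be connected. Suppose that $A\subset Y$ is bounded in the interior of $Y$ by disjoint geodesics, of total length less than $H|A|$, and that $|A|\le|Y|/2$. Passing to a component, we may assume that $A$ is connected. Then each component $B$ of $Y\setminus A$ defines a cut. If some $B$ has $|B|\ge|Y|/2$, its cut violates the hypothesis, because the other side contains $A$. Otherwise the lengths of these cuts add up to less than $H|A|\le H\sum|B|$, and again one of them violates it. So there is no such $A$.

By density we may take $f$ smooth and compactly supported in $X$. Cheeger's argument, applied to the positive and negative parts of $f$ minus its median on $Y$, reduces the lemma to the inequality
\begin{equation}\label{iso}
\min\{|A|,|Y\setminus A|\}\le2\,(1+1/H)\,\ell(\partial A).\tag{B.1}
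\end{equation}
Here $A\subset Y$ is any region whose relative boundary $\partial A$ is smooth, compact and transversal to $\partial Y$.

Let $\gamma$ be a component of $\partial Y$. We claim that the shorter of $\gamma\cap A$ and $\gamma\setminus A$ is no longer than the part of $\partial A$ in the half collar of $\gamma$. If $\partial A$ meets every circle at height $0<\rho<1$, this part has length at least $1\ge\ell(\gamma)$. Otherwise some circle lies in $A$, say. Then every perpendicular segment from $\gamma\setminus A$ to this circle meets $\partial A$, and the projection onto $\gamma$ does not increase length. This proves the claim. Adding the shorter part of each $\gamma$ to $\partial A$, we obtain a family $\Gamma$ of disjoint simple closed curves with $\ell(\Gamma)\le2\ell(\partial A)$.

Each curve of $\Gamma$ is freely homotopic in $Y$ to a point, to a cusp, or to a geodesic that is no longer than the curve. Lift the curve to the cover associated with its cyclic subgroup. There the metric is $d\rho^2+\varphi(\rho)^2d\theta^2$, where $\varphi$ is a multiple of $\sinh$, $\exp$ or $\cosh$, respectively; in the first case we put the origin on the curve. Move each point of the curve along its $\rho$-line to $\rho=0$, $-\infty$ or $0$, respectively. This homotopy stays in $Y$, because $\partial Y$ is geodesic. In all three cases the integral of $\varphi$ along the path is at most the value of $\varphi$ at its starting point. So the area swept out, counted with multiplicity, is at most $\int\varphi\,|d\theta|$, which is at most the length of the curve.

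Add all the swept chains to $A$ modulo $2$. The geodesics obtained are pairwise equal or disjoint. Hence the result is a region $A'$, possibly empty or all of $Y$, whose relative boundary consists of disjoint geodesics of total length at most $\ell(\Gamma)$. Moreover $|A\triangle A'|\le\ell(\Gamma)$. By the first paragraph,
\[
\min\{|A|,|Y\setminus A|\}\le\min\{|A'|,|Y\setminus A'|\}+\ell(\Gamma)\le(1+1/H)\,\ell(\Gamma).
\]
This proves \eqref{iso}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} N. Anantharaman, L. Monk, Friedman--Ramanujan functions in random hyperbolic geometry and application to spectral gaps II, preprint, 2025.

\bibitem{BCL} T. Budzinski, G. Chapuy, B. Louf, Distances and isoperimetric inequalities in random triangulations of high genus, arXiv:2311.04005.

\bibitem{BL} T. Budzinski, B. Louf, Local limits of uniform triangulations in high genus, Invent. Math. 223 (2021), 1--47.

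\bibitem{Bur} M. Burger, Small eigenvalues of Riemann surfaces and graphs, Math. Z. 205 (1990), 395--420.

\bibitem{Bus} P. Buser, Geometry and Spectra of Compact Riemann Surfaces, Birkh\"auser, Boston, 1992.

\bibitem{DN} N. Do, P. Norbury, Weil--Petersson volumes and cone surfaces, Geom. Dedicata 141 (2009), 93--107.

\bibitem{DGN} M. Drmota, O. Gim\'enez, M. Noy, The maximum degree of planar graphs I. Series-parallel graphs, arXiv:1008.5361.

\bibitem{Hide} W. Hide, Spectral gap for Weil--Petersson random surfaces with cusps, Int. Math. Res. Not. (2023).

\bibitem{HT1} W. Hide, J. Thomas, Short geodesics and small eigenvalues on random hyperbolic punctured spheres, arXiv:2209.15568.

\bibitem{HT2} W. Hide, J. Thomas, Large-$n$ asymptotics for Weil--Petersson volumes of moduli spaces of bordered hyperbolic surfaces, arXiv:2312.11412.

\bibitem{KMZ} R. Kaufmann, Yu. Manin, D. Zagier, Higher Weil--Petersson volumes of moduli spaces of stable $n$-pointed curves, Comm. Math. Phys. 181 (1996), 763--787.

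\bibitem{Ke} H. Kesten, On the number of self-avoiding walks, J. Math. Phys. 4 (1963), 960--969.

\bibitem{LX} K. Liu, H. Xu, Recursion formulae of higher Weil--Petersson volumes, Int. Math. Res. Not. (2009), 835--859.

\bibitem{MaZ} Yu. Manin, P. Zograf, Invertible cohomological field theories and Weil--Petersson volumes, Ann. Inst. Fourier 50 (2000), 519--535.

\bibitem{M1} M. Mirzakhani, Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces, Invent. Math. 167 (2007), 179--222.

\bibitem{M2} M. Mirzakhani, Weil--Petersson volumes and intersection theory on the moduli space of curves, J. Amer. Math. Soc. 20 (2007), 1--23.

\bibitem{M3} M. Mirzakhani, Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus, J. Differential Geom. 94 (2013), 267--300.

\bibitem{MP} M. Mirzakhani, B. Petri, Lengths of closed geodesics on random surfaces of large genus, Comment. Math. Helv. 94 (2019), 869--889.

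\bibitem{MZ} M. Mirzakhani, P. Zograf, Towards large genus asymptotics of intersection numbers on moduli spaces of curves, Geom. Funct. Anal. 25 (2015), 1258--1289.

\bibitem{MS} M. Mulase, B. Safnuk, Mirzakhani's recursion relations, Virasoro constraints and the KdV hierarchy, Indian J. Math. 50 (2008), 189--218.

\bibitem{SW} Y. Shen, Y. Wu, Arbitrarily small spectral gaps for random hyperbolic surfaces with many cusps, arXiv:2203.15681.

\bibitem{Wi} E. Witten, Two-dimensional gravity and intersection theory on moduli space, Surveys in Differential Geometry 1 (1991), 243--310.

\bibitem{Z} P. Zograf, Small eigenvalues of automorphic Laplacians in spaces of parabolic forms, J. Soviet Math. 36 (1987), 106--114.

\end{thebibliography}
\end{document}
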